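\documentclass[a4paper,reqno,11pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\usepackage[margin=25truemm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Lo}{\otimes^{\mathbf L}}
\newcommand{\ew}{\varepsilon}
\DeclareMathOperator{\GKdim}{GKdim}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
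\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{\textup{(\theenumi)}}
\numberwithin{equation}{section}

\begin{document}

\title{Gelfand-Kirillov dimensions of Koszul algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, over any field, a real number $\gamma\ge 200$ is the Gelfand-Kirillov dimension of a Koszul algebra if and only if it is the upper limit of a computable sequence of rational numbers. This condition is necessary for every finitely presented connected graded algebra, so in this range Koszulity puts no restriction on the dimension. In particular, the Gelfand-Kirillov dimension of a Koszul algebra need not be an integer, an algebraic number, or even a computable number. We also show that the dimension formula for Segre products and twisted Segre products fails for Koszul algebras. The examples are assembled from Segre products of tensor algebras over finite dimensional algebras.
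\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field. If $A$ is the homogeneous coordinate ring of a projective variety $X$, then the Gelfand-Kirillov (GK) dimension of $A$ is $\dim X+1$. The product of two varieties corresponds to the Segre product $A\circ B=\bigoplus_n A_n\otimes B_n$, and the additivity of dimension reads
\begin{equation}\label{eq-add}
\GKdim A\circ B=\GKdim A+\GKdim B-1.
\end{equation}

In noncommutative algebraic geometry, one takes a graded algebra as the coordinate ring of a space and reads off the dimension of that space from the GK dimension. Koszul algebras are a standard source of such rings. For instance, He and Ueyama \cite{HU} obtain noncommutative products of projective spaces as twisted Segre products $A\circ_\psi B$ of noetherian Koszul Artin-Schelter regular algebras. These factors have rational Hilbert series. For infinite dimensional algebras of polynomial growth generated in degree one, rationality implies that the GK dimensions are integers and that \eqref{eq-add} holds, with or without a twist.

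It has been expected that Koszulity alone is enough for this. Polishchuk and Positselski showed that only finitely many Hilbert series occur among Koszul algebras with a given number of generators, and they conjectured that all these series are rational \cite[Chapters 6 and 7]{PP}; see also \cite{Ko,LP}. If so, every finite GK dimension of a Koszul algebra would be an integer.

Outside the Koszul class the picture is quite different. Every real number $\gamma\ge2$ is the GK dimension of a finitely generated algebra \cite{BK}, and GK dimension is not additive on tensor products \cite{Wa}. Finitely presented graded algebras can have irrational Hilbert series \cite{Sh}, and these series can encode Diophantine equations \cite{An}. Quadratic algebras can have intermediate growth \cite{Ko}. The closest earlier work is that of Belov and Ivanov \cite{BI}, who constructed finitely presented semigroups of non-integer GK dimension. None of these results provides a Koszul example.

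The aim of this paper is to determine which large real numbers are GK dimensions of Koszul algebras. Let us call a real number \emph{$\limsup$-computable} if it equals $\limsup_j q_j$ for a computable sequence $(q_j)$ of rational numbers. Our main result is as follows.

\begin{thm}[Theorem \ref{thm-main}]\label{thm-i1}
For a real number $\gamma\ge200$, the following are equivalent:
\begin{enumerate}
\item $\gamma$ is the GK dimension of a Koszul $k$-algebra;
\item $\gamma$ is the GK dimension of a finitely presented connected graded $k$-algebra;
\item $\gamma$ is $\limsup$-computable.
\end{enumerate}
\end{thm}

Thus there are Koszul algebras of GK dimension $401/2$, of GK dimension $100\pi$, and of GK dimension $200+\Omega$, where $\Omega$ is Chaitin's non-computable constant. Their Hilbert series cannot be rational, so the conjecture above fails already for algebras of polynomial growth. The form of the answer is modelled on Meyerovitch's description of the growth-type invariants of subshifts of finite type \cite{Me}.

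Formula \eqref{eq-add} fails as well, even when all the dimensions involved are integers.

\begin{thm}[Theorem \ref{thm-segre}]\label{thm-i2}
There are Koszul algebras $A$ and $B$ of GK dimension $201$ such that $A\circ B$, and every twisted Segre product $A\circ_\psi B$, has GK dimension $400$.
\end{thm}

To prove these theorems, we work with tensor algebras $T_R(B)$ over a finite dimensional algebra $R$. If the derived tensor powers of the bimodule $B$ are concentrated in degree zero, then replacing $R$ by $k$ in degree zero gives a Koszul algebra (Section \ref{sect-t}). When $R$ has infinite global dimension, the dimensions of these powers are no longer Euler characteristics of finite complexes. In Section \ref{sect-r} we use this freedom to make a bimodule test a polynomial equation, at a cost of only polynomial size. One consequence is a Koszul counterpart of the Diophantine phenomenon of \cite{An}.

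\begin{thm}[Theorem \ref{thm-dio}]\label{thm-i3}
For every $f\in\ZZ[z_1,\dots,z_m]$, there is a Koszul algebra $A$ of finite GK dimension such that
\[
H_A(t)-t^3\sum_{a\in\NN^m,\ f(a)=0}t^{a_1+\dots+a_m}\in\QQ(t).
\]
\end{thm}

In Section \ref{sect-g}, a Segre product of such tests checks the run of a register machine, and the running time of the machine prescribes the growth.

We have not tried to optimize the constant $200$. Our algebras have zero divisors, and we make no claim about the noetherian problem raised in \cite{HU}. The following questions are left open.

\begin{ques}
\begin{enumerate}
\item What is the infimum of the non-integer GK dimensions of Koszul algebras?
\item Is the GK dimension of a noetherian Koszul algebra, or of a Koszul domain, an integer whenever it is finite?
\end{enumerate}
\end{ques}

\section{Preliminaries}

The ground field $k$ is arbitrary, $\otimes$ means $\otimes_k$, and $\dim$ means $\dim_k$. We put $\NN=\{0,1,2,\dots\}$ and $x_+=\max(x,0)$.

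A graded algebra $A=\bigoplus_{n\ge0}A_n$ is \emph{connected} if $A_0=k$, and its Hilbert series is $H_A(t)=\sum_n(\dim A_n)t^n$. We say that $A$ is \emph{Koszul} if $k$ has a resolution by finitely generated graded free modules whose $i$-th term is generated in degree $i$. This condition is left-right symmetric, and it implies that $A$ is generated by $A_1$ with finitely many quadratic relations \cite{Pr,PP}.

For a finitely generated connected graded algebra $A$, one has
\[
\GKdim A=\limsup_{n\to\infty}\frac{\log\sum_{i\le n}\dim A_i}{\log n}
\]
(see \cite[Chapter 6]{KL}). For a nondecreasing and eventually positive function $S$, let
\[
\delta(S)=\limsup_{n\to\infty}\frac{\log S(n)}{\log n}.
\]
Suppose that $e\ge1$ and that there are constants $c,c'>0$ with
\begin{equation}\label{eq-est}
c\,n^{e-1}S(n/2)\le\dim A_n\le c'\,n^{e-1}S(n)\qquad(n\gg0).
\end{equation}
Then $\sum_{i\le n}\dim A_i$ lies between constant multiples of $n^eS(n/4)$ and $n^eS(n)$, so
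\begin{equation}\label{eq-gk}
\GKdim A=e+\delta(S).
\end{equation}

A twisting map in the sense of \cite{HU} is a bijection $\psi:B\otimes A\to A\otimes B$ that preserves both gradings and is compatible with the units and multiplications. The \emph{twisted Segre product} $A\circ_\psi B$ is the space $\bigoplus_nA_n\otimes B_n$ with the product $(a\otimes b)(a'\otimes b')=a\,\psi(b\otimes a')\,b'$. The flip gives $A\circ B$. Since $\psi$ is bijective, $A\circ_\psi B$ is generated in degree one whenever $A$ and $B$ are.

For a finite alphabet $\Sigma$, we write $\Sigma^*$ for the set of words and $\ew$ for the empty word. The length of $w$ is $|w|$, and $|w|_x$ is the number of occurrences of the letter $x$ in $w$. A \emph{factor} of a word is a subword formed by consecutive letters. A language $L\subseteq\Sigma^*$ is \emph{regular} if it is accepted by a finite automaton, or equivalently, if it has only finitely many quotients $u^{-1}L=\{v\mid uv\in L\}$. Regular languages are closed under Boolean operations, and under images and preimages of letter-to-letter maps \cite[Chapter 3]{HoU}.

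We need one fact from computability theory.

\begin{lem}[{\cite[Chapter 14]{Mi}}]\label{lem-minsky}
For every computable function $j\mapsto(a_j,b_j)$ from $\NN$ to $\NN^2$, there is a counter machine with four counters which, started on $(j,0,0,0)$, halts on $(a_j,b_j,0,0)$.
\end{lem}

Indeed, Minsky simulates any counter machine on two counters by storing its contents $(c_1,c_2,\dots)$ as $2^{c_1}3^{c_2}\cdots$. Two more counters suffice to encode the input and decode the output.

\section{Tensor algebras over finite dimensional algebras}\label{sect-t}

In this section, we obtain Koszul algebras from bimodules and introduce some operations on these bimodules. The letter $R$ denotes a finite dimensional algebra, and all $R$-modules and $R$-bimodules that we start from are finite dimensional.

\subsection{A criterion for Koszulity}

For an $R$-bimodule $B$, let $B^n$ be its $n$-th tensor power over $R$, with $B^0=R$. Put
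\[
A(R,B)=k\oplus B\oplus B^2\oplus\cdots\ \subseteq\ T_R(B).
\]
We say that $B$ is \emph{Tor-independent} if every derived power $B\Lo_R\cdots\Lo_RB$ has homology only in degree zero.

The next proposition is an instance of Positselski's principle that Koszulity does not depend on the degree zero component \cite{Po}. We give a direct proof.

\begin{prop}\label{prop-kos}
If $B$ is Tor-independent, then $A=A(R,B)$ is Koszul.
\end{prop}

\begin{proof}
Call a finite dimensional left $R$-module $Z$ \emph{good} if $\Tor_i^R(B^n,Z)=0$ for all $i,n\ge1$. By hypothesis $B$ is good. If $Z$ is good, then so is $B\otimes_RZ$, because
\[
B^n\Lo_R(B\otimes_RZ)\simeq B^n\Lo_RB\Lo_RZ\simeq B^{n+1}\Lo_RZ.
\]
The module $B\otimes Z$ is a direct sum of copies of $B$, so it is good too. The long exact sequence for $\Tor$ then shows that $Z'=\Ker(B\otimes Z\to B\otimes_RZ)$ is good, and that
\[
0\longrightarrow B^n\otimes_RZ'\longrightarrow B^{n+1}\otimes Z\longrightarrow B^{n+1}\otimes_RZ\longrightarrow0
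\]
is exact for all $n\ge0$. In terms of the graded left $A$-modules $\Phi(Z)=\bigoplus_{n\ge0}B^n\otimes_RZ$, we obtain an exact sequence
\[
0\longrightarrow\Phi(Z')(-1)\longrightarrow A\otimes Z\longrightarrow\Phi(Z)\longrightarrow0.
\]
Iterating, we see that $\Phi(Z)$ has a linear resolution by finitely generated free modules. Since $A_{\ge1}=\Phi(B)(-1)$, the algebra $A$ is Koszul.
\end{proof}

\begin{rem}
We have $A(R\otimes R',B\otimes B')=A(R,B)\circ A(R',B')$. Moreover, if $B$ is free of rank $m$ as a right module, then its left action is given by a homomorphism $R\to M_m(R)$, like the one that describes a twisting map in \cite[Section 3]{HU}. In that case $A(R,B)$ is a twisted Segre product of $k\langle x_1,\dots,x_m\rangle$ and $A(R,R)$, except that the twisting map need not be bijective.
\end{rem}

\subsection{Systems}

\begin{dfn}
Let $\Sigma$ be a finite alphabet. Consider a tuple $\bS=(R,N,(B_x)_{x\in\Sigma},M)$, where $N$ is a right $R$-module, the $B_x$ are $R$-bimodules, and $M$ is a left $R$-module. We call $\bS$ a \emph{system} over $\Sigma$ if, for every word $x_1\cdots x_n$ with $n\ge0$, the complex
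\[
N\Lo_RB_{x_1}\Lo_R\cdots\Lo_RB_{x_n}\Lo_RM
\]
has homology only in degree zero, and the same holds when $N$, $M$, or both are omitted.

For $w=x_1\cdots x_n$, put $B_w=B_{x_1}\otimes_R\cdots\otimes_RB_{x_n}$, with $B_\ew=R$. The \emph{value} and the \emph{size} of $\bS$ are the functions
\[
F_\bS(w)=\dim N\otimes_RB_w\otimes_RM\qquad\text{and}\qquad G_\bS(w)=\dim B_w.
\]
\end{dfn}

The dimensions of $N\otimes_RB_w$, $B_w\otimes_RM$ and $N\otimes_RB_w\otimes_RM$ are all bounded by a constant multiple of $G_\bS(w)$.

\begin{lem}\label{lem-op}
\begin{enumerate}
\item For systems $\bS$ and $\bS'$ over $\Sigma$, there is a system $\bS\circ\bS'$ with value $F_\bS F_{\bS'}$ and size $G_\bS G_{\bS'}$. We call it the \emph{Segre product}.
\item Let $\bS$ be a system over $\Sigma$, and let $y\notin\Sigma$. There is a system $\bS^y$ over $\Sigma\cup\{y\}$ which has the same value and size as $\bS$ on $\Sigma^*$, and which satisfies
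\[
F_{\bS^y}(w)=\prod_{i=0}^mF_\bS(w_i),\qquad
G_{\bS^y}(w)\le c\,G_\bS(w_0)\,G_\bS(w_m)\prod_{0<i<m}F_\bS(w_i)
\]
for $w=w_0yw_1\cdots yw_m$ with $m\ge1$ and $w_i\in\Sigma^*$. Here $c$ is a constant.
\item For a nonempty regular language $L$, there is a system whose value is the indicator function of $L$, and whose size is bounded and vanishes on all words that are not factors of words in $L$.
\item For a subset $\Sigma^+\subseteq\Sigma$, there is a system whose value and size at $w$ are both $2^\ell$, where $\ell=\sum_{x\in\Sigma^+}|w|_x$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Take $(R\otimes R',N\otimes N',(B_x\otimes B'_x)_x,M\otimes M')$ and apply the K\"unneth formula.

(ii) Adjoin the bimodule $B_y=M\otimes N$. Each derived product then splits, at the occurrences of $y$, into a tensor product over $k$ of derived products belonging to $\bS$. Hence $\bS^y$ is a system. The two assertions follow from
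\[
B_w=(B_{w_0}\otimes_RM)\otimes\bigotimes_{0<i<m}(N\otimes_RB_{w_i}\otimes_RM)\otimes(N\otimes_RB_{w_m}).
\]

(iii) Choose a deterministic automaton for $L$, and delete the states that do not lie on an accepting path. Let $R$ be the product of copies of $k$ indexed by the remaining states, and let $B_x$ have the transitions labelled $x$ as a basis. Let $N$ be the simple module at the initial state, and $M$ the sum of the simple modules at the accepting states. Since $R$ is semisimple, this is a system.

(iv) Take $R=N=M=k$, with $B_x=k^2$ for $x\in\Sigma^+$ and $B_x=k$ otherwise.
\end{proof}

\subsection{The Koszul algebras of a system}

Let $\bS=(R,N,(B_x),M)$ be a system with value $F$ and size $G$. For $i=1,2$, let $R_i$ be a finite product of copies of $k$, let $Y_i$ be an $R_i$-bimodule, and put $h_i(t)=\sum_{n\ge0}(\dim Y_i^n)t^n$. Define
\[
\widehat R=R_1\times R\times R_2,\qquad
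\widehat B=Y_1\oplus(R_1\otimes N)\oplus\bigoplus_{x\in\Sigma}B_x\oplus(M\otimes R_2)\oplus Y_2.
\]
Here $R_1\otimes N$ is an $R_1$-$R$-bimodule and $M\otimes R_2$ is an $R$-$R_2$-bimodule. The tensor powers of $\widehat B$ are direct sums of the spaces
\[
Y_1^i,\quad Y_2^j,\quad B_w,\quad Y_1^i\otimes(N\otimes_RB_w),\quad(B_w\otimes_RM)\otimes Y_2^j,\quad Y_1^i\otimes(N\otimes_RB_w\otimes_RM)\otimes Y_2^j.
\]
The derived powers decompose in the same way. As $R_1$ and $R_2$ are semisimple, $\widehat B$ is Tor-independent. By Proposition \ref{prop-kos}, $A=A(\widehat R,\widehat B)$ is a Koszul algebra, and
\begin{equation}\label{eq-hilb}
\begin{split}
H_A(t)={}&1+\sum_{i=1,2}\bigl(h_i(t)-h_i(0)\bigr)+\sum_{w\ne\ew}G(w)t^{|w|}
+t\,h_1(t)\sum_w\dim(N\otimes_RB_w)\,t^{|w|}\\
&+t\,h_2(t)\sum_w\dim(B_w\otimes_RM)\,t^{|w|}+t^2h_1(t)h_2(t)\sum_wF(w)t^{|w|}.
\end{split}
\end{equation}

Only the last term contains both $h_1$ and $h_2$. We can therefore make it dominate all the others.

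\begin{prop}\label{prop-pad}
Let $\bS$ be a system whose value is not identically zero. Suppose that $\sum_{|w|\le n}G_\bS(w)=O(n^C)$ for an integer $C\ge1$. Then, for every integer $e\ge2C$, there is a Koszul algebra $A$ satisfying \eqref{eq-est} with $S(n)=\sum_{|w|\le n}F_\bS(w)$.
\end{prop}

\begin{proof}
Put $P_1=C$ and $P_2=e-C$. Let $Y_i$ be the space of upper triangular $P_i\times P_i$ matrices, viewed as a bimodule over the algebra $R_i$ of diagonal matrices. Then $\dim Y_i^n=\binom{n+P_i}{P_i-1}$. Hence the coefficient of $t^n$ in $h_1h_2$ lies between positive constant multiples of $(n+1)^{e-1}$.

It follows that, for $n\gg0$, the coefficient of $t^n$ in the last term of \eqref{eq-hilb} lies between positive constant multiples of $n^{e-1}S(n/2)$ and $n^{e-1}S(n)$. In each of the other terms this coefficient is $O(n^{P_i-1+C})$ for $i=1$ or $i=2$, and hence is $O(n^{e-1})$. Since $S(n)\ge1$ for $n\gg0$, the result follows.
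\end{proof}

\section{Regular complexes}\label{sect-r}

This section is the core of the paper. We construct a system whose value detects the zeros of a polynomial and whose size is polynomially bounded. Fix a finite alphabet $\Sigma$.

\subsection{Regular families and regular maps}

A \emph{regular family} is a regular language $E\subseteq\Theta^*$, where $\Theta$ is a finite alphabet equipped with a map $p:\Theta\to\Sigma$. We extend $p$ to words letter by letter, and we view $E$ as the family of finite sets
\[
E(w)=\{u\in E\mid p(u)=w\}\qquad(w\in\Sigma^*).
\]
We also write $E$ for the family of vector spaces $kE(w)$ with these sets as bases.

For regular families $E\subseteq\Theta^*$ and $E'\subseteq\Theta'^*$, the sets $E(w)\times E'(w)$ form a regular family $E\times E'$ over the alphabet $\Theta\times_\Sigma\Theta'$. A \emph{regular relation} is a regular sublanguage $\rho\subseteq E\times E'$. It gives linear maps
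\[
\rho(w):kE(w)\longrightarrow kE'(w),\qquad u\longmapsto\sum_{(u,u')\in\rho}u'.
\]
A \emph{regular map} between finite direct sums of regular families is a matrix whose entries are linear combinations of regular relations. Transposes and tensor products of regular maps are regular. A \emph{regular complex} is a sequence of regular maps that gives a complex for each $w$.

By the closure properties of regular languages, a relation defined from regular relations by a first-order formula, with quantifiers ranging over the sets $E(w)$, is again regular. This is the basic principle of automatic structures \cite{KN}. After ordering $\Theta$, the lexicographic order on the sets $E(w)$ is a regular relation. Hence so is the successor relation, and the least and greatest elements form regular families.

\subsection{From complexes to systems}

\begin{prop}\label{prop-real}
Let $C=(C_2\to C_1\to C_0)$ and $C'=(C'_2\to C'_1\to C'_0)$ be regular complexes, and let $\omega:C_2\to C'_0$ and $\omega':C'_2\to C_0$ be regular maps. Assume, for every $w\in\Sigma^*$, that $H_1(C(w))=H_1(C'(w))=0$ and that $\omega$ and $\omega'$ induce isomorphisms
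\[
H_2(C(w))\cong H_0(C'(w))\qquad\text{and}\qquad H_2(C'(w))\cong H_0(C(w)).
\]
Then there is a system $\bS=(R,N,(B_x),M)$ with the following properties:
\begin{enumerate}
\item $F_\bS(w)=\dim H_0(C(w))$;
\item there is a constant $c$ such that
\[
G_\bS(w)\le c\sum_{|v|,|v'|\le c}\dim\bigl(C(vwv')\oplus C'(vwv')\bigr),
\]
where the dimension of a complex means the sum of the dimensions of its terms;
\item the three series $\sum_w\dim(B_w)t^{|w|}$, $\sum_w\dim(N\otimes_RB_w)t^{|w|}$ and $\sum_w\dim(B_w\otimes_RM)t^{|w|}$ are rational.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: an eventually periodic resolution.}
For $s\ge0$, let $(C^{(s)},\omega^{(s)})$ be $(C,\omega)$ if $s$ is even and $(C',\omega')$ if $s$ is odd. Put $C^{(s)}=0$ for $s<0$. Define
\[
T_n=C_0^{(n)}\oplus C_1^{(n-1)}\oplus C_2^{(n-2)},\qquad
d_n(\xi_0,\xi_1,\xi_2)=(d\xi_1+\omega^{(n-2)}\xi_2,\ d\xi_2,\ 0),
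\]
where $d$ denotes the differentials of $C$ and $C'$. This is a regular complex. We have $T_{n+2}=T_n$ for $n\ge2$ and $d_{n+2}=d_n$ for $n\ge3$. Clearly $H_0(T(w))=H_0(C(w))$.

We claim that $H_n(T(w))=0$ for $n\ge1$. Let $(\xi_0,\xi_1,\xi_2)$ be a cycle of degree $n$. Then $d\xi_2=0$ and $\omega^{(n-2)}\xi_2$ lies in the image of $d$, so $\xi_2=0$. Thus $d\xi_1=0$, and so $\xi_1=d\eta$ for some $\eta\in C_2^{(n-1)}(w)$. After subtracting $d_{n+1}(0,0,\eta)$, we may assume $\xi_1=0$. Finally, the hypothesis on $\omega^{(n-1)}$ gives $\xi_0=d\eta_1+\omega^{(n-1)}\eta_2$ with $d\eta_2=0$. Hence $(\xi_0,0,0)=d_{n+1}(0,\eta_1,\eta_2)$, which proves the claim.

\emph{Step 2: a finite category.}
List the regular families occurring as summands of the six terms of $C$ and $C'$ as $E_1,\dots,E_m$, using a separate index for each occurrence. We may assume that they are nonempty and use a single alphabet $\Theta$. The four differentials and the maps $\omega,\omega'$ involve finitely many regular relations $\rho\subseteq E_i\times E_j$. Regard each of them as an arrow $i\to j$. The resulting quiver has no path of length three, since $\omega$ and $\omega'$ go from terms with no incoming arrows to terms with no outgoing arrows.

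Consider the pairs $(i,X)$, where $X=u^{-1}E_i$ is a nonempty quotient of $E_i$. There are finitely many of them, and each $X$ is a regular family. For an arrow $\rho\subseteq E_i\times E_j$ and words $u,u'$ with $p(u)=p(u')$, the quotient
\[
(u,u')^{-1}\rho\subseteq u^{-1}E_i\times u'^{-1}E_j
\]
is a regular relation. When it is nonempty, we regard it as a morphism from $(i,u^{-1}E_i)$ to $(j,u'^{-1}E_j)$. Finitely many morphisms arise in this way.

Let $\cL$ be the $k$-linear category whose objects are the finite direct sums of pairs $(i,X)$, and whose morphisms are generated by those just described. Here a morphism $f$ \emph{is} its family of linear maps $(f(w))_{w\in\Sigma^*}$, so two morphisms with the same values are equal. The $\Hom$ spaces of $\cL$ are finite dimensional, because the quiver has no path of length three. Moreover, $T$ is a complex in $\cL$.

For $x\in\Sigma$, put
\[
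\partial_x(i,X)=\bigoplus_{p(\theta)=x}(i,\theta^{-1}X),
\]
where $\theta$ ranges over $\Theta$ and empty quotients are omitted. Extend this to direct sums. Splitting off the first letter identifies $(\partial_xP)(w)$ with $P(xw)$ for every object $P$. For a morphism $f$, put $(\partial_xf)(w)=f(xw)$. This rule is linear and respects composition. It sends a generating morphism $\rho'$ to the matrix with entries $(\theta,\theta')^{-1}\rho'$, and these are again generating morphisms or zero. Hence $\partial_x$ is a $k$-linear endofunctor of $\cL$.

\emph{Step 3: bimodules.}
Let $\mathbf X$ be the direct sum of all pairs $(i,X)$, and let $\Lambda=\End_\cL(\mathbf X)$. For an object $P$, the right $\Lambda$-module $\overline P=\Hom_\cL(\mathbf X,P)$ is projective. Put
\[
W_x=\overline{\partial_x\mathbf X}\qquad\text{and}\qquad V=\mathbf X(\ew).
\]
Then $W_x$ is a $\Lambda$-bimodule, with left action given by $\partial_x$, and $V$ is a left $\Lambda$-module. The natural maps
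\begin{align*}
\overline P\otimes_\Lambda W_x&\longrightarrow\overline{\partial_xP},& f\otimes g&\longmapsto(\partial_xf)g,\\
\overline P\otimes_\Lambda V&\longrightarrow P(\ew),& f\otimes v&\longmapsto f(\ew)v
\end{align*}
are isomorphisms for $P=\mathbf X$, and hence for all $P$ by additivity. For $w=x_1\cdots x_n$, write $W_w=W_{x_1}\otimes_\Lambda\cdots\otimes_\Lambda W_{x_n}$. We obtain isomorphisms, natural in $P$,
\begin{equation}\label{eq-eval}
\overline P\otimes_\Lambda W_w\cong\overline{\partial_{x_n}\cdots\partial_{x_1}P}
\qquad\text{and}\qquad
\overline P\otimes_\Lambda W_w\otimes_\Lambda V\cong P(w).
\end{equation}

\emph{Step 4: turning the complex $T$ into a module.}
Let $\Gamma$ be the path algebra of the quiver
\[
0\longleftarrow1\longleftarrow2\rightleftarrows3
\]
modulo all paths of length two, with paths composed from left to right. Put $[n]=n$ for $0\le n\le3$ and $[n]=[n-2]$ for $n\ge4$. For $n\ge1$, let $\gamma_n\in e_{[n]}\Gamma e_{[n-1]}$ be the arrow from $[n]$ to $[n-1]$.

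Exactly one arrow ends at each vertex, so $\Gamma e_{[n]}$ has the basis $e_{[n]},\gamma_{n+1}$. Therefore right multiplication by the arrows gives a projective resolution
\begin{equation}\label{eq-res}
\cdots\longrightarrow\Gamma e_{[2]}\xrightarrow{\ \gamma_2\ }\Gamma e_{[1]}\xrightarrow{\ \gamma_1\ }\Gamma e_{[0]}
\end{equation}
of the simple left module $S_0$ at the vertex $0$. Define
\[
R=\Lambda\otimes\Gamma,\qquad N=\overline{T_0}\oplus\overline{T_1}\oplus\overline{T_2}\oplus\overline{T_3},\qquad B_x=W_x\otimes\Gamma,\qquad M=V\otimes S_0.
\]
Here $Ne_i=\overline{T_i}$, and $\gamma_n$ acts on $N$ by $d_n$. By Step 1, this makes $N$ a right $R$-module.

Each $B_x$ is projective as a right $R$-module. Hence the derived products that do not involve $N$ are concentrated in degree zero, where they equal
\[
B_w=W_w\otimes\Gamma\qquad\text{and}\qquad B_w\otimes_RM=(W_w\otimes_\Lambda V)\otimes S_0.
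\]
Since $N$ is projective over $\Lambda$, we have
\[
N\Lo_R(Z\otimes Z')\simeq(N\otimes_\Lambda Z)\Lo_\Gamma Z'
\]
for every left $\Lambda$-module $Z$ and every left $\Gamma$-module $Z'$. Taking $Z=W_w$ and $Z'=\Gamma$, we see that $N\Lo_RB_w$ is concentrated in degree zero, where it equals $N\otimes_\Lambda W_w$. Taking $Z=W_w\otimes_\Lambda V$ and $Z'=S_0$, and using \eqref{eq-eval} and \eqref{eq-res}, we get
\[
N\Lo_R(B_w\otimes_RM)\simeq T(w).
\]
By Step 1, we have constructed a system satisfying (i).

\emph{Step 5: sizes.}
The object $\partial_{x_n}\cdots\partial_{x_1}(i,X)$ is the direct sum of the pairs $(i,u^{-1}X)$, taken over the words $u$ with $p(u)=w$ and $u^{-1}X\ne\emptyset$. Let $c$ bound the number of quotients of each $E_i$. Choose a word $u_0$ of length at most $c$ with $X=u_0^{-1}E_i$. For each $u$ as above, there is a word $u'$ of length at most $c$ with $u_0uu'\in E_i$. Thus the number of such $u$ is at most $\sum_{|v|,|v'|\le c}|E_i(vwv')|$. By \eqref{eq-eval}, (ii) holds after enlarging $c$.

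Finally, let $\mu_x$ be the matrix recording how often each pair $(i,X)$ occurs in the image of each pair under $\partial_x$. By \eqref{eq-eval}, each of the three dimensions in (iii) is a fixed linear function of $\mu_{x_1}\cdots\mu_{x_n}$. Its generating series is the same linear function of $(1-t\sum_x\mu_x)^{-1}$, so it is rational.
\end{proof}

\subsection{Testing a polynomial equation}

Let $L\subseteq\Sigma^*$ be a regular language. A function $f:L\to\ZZ$ is \emph{piecewise polynomial of degree at most $D$} if $L$ is a finite disjoint union of regular languages, on each of which $f$ is a polynomial of degree at most $D$ in the numbers $|w|_x$ with integer coefficients.

\begin{prop}\label{prop-test}
Let $L$ be a regular language with $\ew\notin L$, and let $f:L\to\NN$ be piecewise polynomial of degree at most $D$. Then there is a system $\bS$ with the following properties:
\begin{enumerate}
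\item $F_\bS$ is the indicator function of $\{w\in L\mid f(w)=0\}$;
\item $G_\bS(w)=O((|w|+1)^{4D})$, and $G_\bS(w)=0$ unless $w$ is a factor of a word in $L$;
\item the three series in Proposition \ref{prop-real}\textup{(iii)} are rational.
\end{enumerate}
\end{prop}

\begin{proof}
Write $1-f=b-a$, where $a$ and $b$ are piecewise polynomial of degree at most $D$ with coefficients in $\NN$. On a regular piece of $L$, a monomial $|w|_{x_1}\cdots|w|_{x_d}$ counts the $d$-tuples of positions in $w$ that carry the letters $x_1,\dots,x_d$. Marking these positions on $d$ extra tracks gives a regular family. Since $\ew\notin L$, disjoint unions of such families can be formed by tagging all letters. Hence there are regular families $I$ and $J$, empty outside $L$, such that
\[
|I(w)|=a(w)+1\qquad\text{and}\qquad|J(w)|=b(w)+1\qquad(w\in L).
\]
Using the lexicographic order, we identify these sets with $\{0,\dots,a\}$ and $\{0,\dots,b\}$, where $a=a(w)$ and $b=b(w)$.

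Consider the regular subfamilies $U=\{(i,j)\mid i<a\}$ and $U'=\{(i,j)\mid j<b\}$ of $I\times J$. Define a regular map
\[
\phi:U\longrightarrow U',\qquad(i,j)\longmapsto(i+1,j)-(i,j-1),
\]
where a term that does not belong to $U'$ is omitted.

A vector with coordinates $\xi_{ij}$ lies in $\Ker\phi(w)$ if and only if $\xi_{i-1,j}=\xi_{i,j+1}$ for $0\le i\le a$ and $0\le j<b$, where we set $\xi_{-1,j}=\xi_{a,j}=0$. In other words, $\xi$ is constant along diagonals, and it vanishes on each diagonal that meets the column $i=-1$ or the column $i=a$. The transpose $\phi^t$ is treated in the same way, with rows in place of columns. Thus $\Ker\phi(w)$ and $\Ker\phi^t(w)$ have the respective bases
\[
\kappa_s=\sum_{j=0}^b(s+j,j)\quad(0\le s<a-b)
\qquad\text{and}\qquad
\kappa'_s=\sum_{i=0}^a(i,s+i)\quad(0\le s<b-a).
\]
In particular, $\phi(w)$ is injective or surjective, and $\dim\Coker\phi(w)=(b-a)_+$.

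Let $\pi:U\to U$ be the coordinate projection onto the span of the elements $(i,0)$, and let $\pi':U'\to U'$ be the coordinate projection onto the span of the elements $(0,j)$. Both are regular maps. For the standard bilinear forms, we have
\[
\langle\pi\kappa_s,\kappa_{s'}\rangle=\delta_{ss'}\qquad\text{and}\qquad\langle\pi'\kappa'_s,\kappa'_{s'}\rangle=\delta_{ss'}.
\]
Hence, in any characteristic, $\pi$ and $\pi'$ induce isomorphisms
\begin{equation}\label{eq-pi}
\Ker\phi(w)\cong\Coker\phi^t(w)\qquad\text{and}\qquad\Ker\phi^t(w)\cong\Coker\phi(w).
\end{equation}

Let $K=(U\xrightarrow{\phi}U')$ and $K'=(U'\xrightarrow{\phi^t}U)$, both placed in degrees $1$ and $0$. Put
\[
C=K\otimes K,\qquad C'=K'\otimes K',\qquad\omega=\pi\otimes\pi,\qquad\omega'=\pi'\otimes\pi'.
\]
Each of $K(w)$ and $K'(w)$ has homology in at most one degree, so $H_1(C(w))=H_1(C'(w))=0$ by the K\"unneth formula. Together with \eqref{eq-pi}, the same formula shows that the remaining hypotheses of Proposition \ref{prop-real} hold.

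The resulting system has value $0$ outside $L$. On $L$ its value is $(b-a)_+^2=(1-f)_+^2$, which proves (i) because $f$ takes values in $\NN$. Outside $L$, the complexes $C(w)$ and $C'(w)$ vanish. On $L$, their dimensions are at most $4(a+1)^2(b+1)^2=O(|w|^{4D})$. This gives (ii), and (iii) is part of Proposition \ref{prop-real}.
\end{proof}

\begin{thm}\label{thm-dio}
For every $f\in\ZZ[z_1,\dots,z_m]$, there is a Koszul algebra $A$ of finite GK dimension such that
\[
H_A(t)-t^3\sum_{a\in\NN^m,\ f(a)=0}t^{a_1+\dots+a_m}\in\QQ(t).
\]
\end{thm}

\begin{proof}
Apply Proposition \ref{prop-test} to the language $L=\{x_0x_1^{a_1}\cdots x_m^{a_m}\mid a\in\NN^m\}$ and the function $f(a)^2$. Then use \eqref{eq-hilb} with $R_1=R_2=k$ and $Y_1=Y_2=0$. All terms except the last are rational, and the last is the displayed sum. The words of $L$ have only $O(n^m)$ factors of length at most $n$, so Proposition \ref{prop-test}(ii) shows that $\dim A_n$ is polynomially bounded.
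\end{proof}

\begin{ex}
For $f=z_1+z_2+3-z_1^2$, we obtain a Koszul algebra of finite GK dimension whose Hilbert series differs from $\sum_nt^{n^2}$ by a rational function.
\end{ex}

\section{Gelfand-Kirillov dimensions}\label{sect-g}

In this section, we prove Theorems \ref{thm-i1} and \ref{thm-i2}. We first attach a Koszul algebra to a register machine. It is essential that the exponent governing the size of our system does not depend on the machine.

\subsection{The Koszul algebra of a machine}

A \emph{machine} $\cM$ has a finite set $Q$ of states, an initial state, a different halting state, and a set of \emph{marked} states. A \emph{configuration} is a pair $(q,c)\in Q\times\NN^5$. If $q$ is not the halting state, then the next configuration is $(q',\varphi(c))$. Here the state $q'$ and the map $\varphi$ depend only on $q$ and on the set of indices $i$ with $c_i=0$. We require that $\varphi$ is given by integer polynomials of degree at most $2$, and that $\varphi(c)\in\NN^5$. Counter machines with at most five counters are special cases. The \emph{run on input $j$} starts in the initial state with $c=(j,0,0,0,0)$.

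\begin{prop}\label{prop-mach}
Suppose that, for each $j\in\NN$, the run of $\cM$ on input $j$ halts after $t_j\ge j$ steps, contains $m_j$ configurations with a marked state, and has all its register values bounded by a fixed multiple of $t_j$. Then there are integers $n_j$ with $\log_2n_j=t_j+O(1)$ such that, for every integer $e\ge168$, some Koszul algebra satisfies \eqref{eq-est} with
\[
S(n)=\sum_{n_j\le n}2^{m_j}.
\]
\end{prop}

\begin{proof}
We add a sixth register, which is $1$ at the start and is doubled at each step. From now on, configurations have six registers, and the sixth is required to be positive. We write $\kappa\to\kappa'$ if $\kappa'$ is the configuration that follows $\kappa$.

\emph{Step 1: the system.}
For $s\in\ZZ/2$, take letters $q^{(s)}$ $(q\in Q)$, letters $x_1^{(s)},\dots,x_6^{(s)}$, and a \emph{separator} $y_s$. Let $\Sigma$ consist of all these letters. Encode a configuration $\kappa=(q,c)$ by the word
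\[
[\kappa]_s=q^{(s)}\,(x_1^{(s)})^{c_1}\cdots(x_6^{(s)})^{c_6}.
\]
Let $H$ be the regular language of all words
\begin{equation}\label{eq-hist}
[\kappa_0]_0\,y_0\,[\kappa_1]_1\,y_1\,[\kappa_2]_0\,y_0\cdots[\kappa_t]_t\qquad(t\ge1),
\end{equation}
where $\kappa_0$ has the initial state and registers of the form $(j,0,0,0,0,1)$, and $\kappa_t$ has the halting state. No relation between consecutive configurations is imposed in $H$.

For $s\in\ZZ/2$, let $L_s$ be the regular language over $\Sigma\setminus\{y_{s+1}\}$ consisting of the following words:
\begin{itemize}
\item all words $[\kappa]_0$ and $[\kappa]_1$;
\item all words $[\kappa]_s\,y_s\,[\kappa']_{s+1}$, where $\kappa=(q,c)$ is not halting and $\kappa'=(q',c')$ has the state that $\cM$ prescribes after $\kappa$.
\end{itemize}
Define $f_s=0$ on words of the first kind. On words of the second kind, define
\[
f_s=(c'_6-2c_6)^2+\sum_{i=1}^5\bigl(c'_i-\varphi_i(c_1,\dots,c_5)\bigr)^2,
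\]
where $\varphi$ is the map prescribed at $\kappa$. Then $f_s$ is piecewise polynomial of degree at most $4$.

Proposition \ref{prop-test} gives a system $\bS_s$ over $\Sigma\setminus\{y_{s+1}\}$ of size $O((|w|+1)^{16})$. Its value is $1$ on the words of the first kind and on the words $[\kappa]_sy_s[\kappa']_{s+1}$ with $\kappa\to\kappa'$, and is $0$ on all other words.

Let $\bS_H$ be the system of Lemma \ref{lem-op}(iii) for $H$. Let $\bS_+$ be the system of Lemma \ref{lem-op}(iv) for the letters $q^{(s)}$ with $q$ marked. Form the Segre product
\[
\bS=\bS_0^{\,y_1}\circ\bS_1^{\,y_0}\circ\bS_H\circ\bS_+.
\]

\emph{Step 2: its value.}
The value of $\bS$ vanishes outside $H$. On a word \eqref{eq-hist}, the first factor checks that $\kappa_i\to\kappa_{i+1}$ for even $i$, and the second checks this for odd $i$. Hence $F_\bS$ is supported on the words $w_j$ that encode the runs of $\cM$, and $F_\bS(w_j)=2^{m_j}$.

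Put $n_j=|w_j|$. The sixth register contributes $2^{t_j+1}-1$ letters to $w_j$, and there are $O(t_j^2)$ other letters. Thus $\log_2n_j=t_j+O(1)$.

\emph{Step 3: its size.}
Let $|w|\le n$ and $G_\bS(w)\ne0$. Then $w$ is a factor of a word in $H$. There are $O(n^6)$ factors of length at most $n$ of the words $[\kappa]_s$. Either $w$ is one of these, in which case we put $m=0$, or
\[
w=u\,y_{s}\,[\kappa_1]_{s+1}\,y_{s+1}\cdots[\kappa_m]_{s+m}\,y_{s+m}\,u'\qquad(m\ge0),
\]
where $u$ and $u'$ are such factors.

For $1\le i<m$, the word $[\kappa_i]_{s+i}\,y_{s+i}\,[\kappa_{i+1}]_{s+i+1}$ stands between two consecutive occurrences of $y_{s+i+1}$ in $w$. By Lemma \ref{lem-op}(ii), the value of $\bS_{s+i}$ on it is nonzero, so $\kappa_i\to\kappa_{i+1}$. Consequently $w$ is determined by $u$, $u'$, $\kappa_1$, $s$ and $m$. This leaves $O(n^{6+6+6+1})=O(n^{19})$ possibilities for $w$.

If $m\ge1$, then the sixth register of $\kappa_m$ is at least $2^{m-1}$. Hence $2^m\le2n$ in all cases. Since $w$ contains at most $m+2$ state letters, $G_{\bS_+}(w)\le8n$. By Lemma \ref{lem-op}(ii), each of the first two factors of $\bS$ has size $O(n^{32})$ at $w$, and the size of $\bS_H$ is bounded. Therefore $G_\bS(w)=O(n^{65})$, and
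\[
\sum_{|w|\le n}G_\bS(w)=O(n^{84}).
\]
Now apply Proposition \ref{prop-pad} with $C=84$.
\end{proof}

\begin{lem}\label{lem-delta}
In Proposition \ref{prop-mach}, we have $\delta(S)=\limsup_jm_j/t_j$.
\end{lem}

\begin{proof}
Let $\alpha$ be the right-hand side. Since $S(n_j)\ge2^{m_j}$ and $\log_2n_j=t_j+O(1)\to\infty$, we have $\delta(S)\ge\alpha$. Conversely, for each $\eta>0$ we have $2^{m_j}=O(n_j^{\alpha+\eta})$. As $t_j\ge j$, only $O(\log n)$ indices satisfy $n_j\le n$. Hence $S(n)=O(n^{\alpha+\eta}\log n)$.
\end{proof}

\subsection{The possible dimensions}

\begin{thm}\label{thm-main}
For a real number $\gamma\ge200$, the following are equivalent:
\begin{enumerate}
\item $\gamma$ is the GK dimension of a Koszul $k$-algebra;
\item $\gamma$ is the GK dimension of a finitely presented connected graded $k$-algebra;
\item $\gamma$ is $\limsup$-computable.
\end{enumerate}
\end{thm}

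\begin{proof}
(i) $\Rightarrow$ (ii). A Koszul algebra is quadratic.

(ii) $\Rightarrow$ (iii). The coefficients of a finite set of homogeneous relations lie in a finitely generated subfield of $k$. Such a field is a finite extension of a rational function field over the prime field, so its arithmetic is computable. By Gaussian elimination, $n\mapsto\dim A_n$ is a computable function. For $n\ge2$, we can therefore compute a rational number within $1/n$ of $\log(\sum_{i\le n}\dim A_i)/\log n$. The upper limit of these numbers is $\GKdim A$.

(iii) $\Rightarrow$ (i). Put $e=\lfloor\gamma\rfloor$ and $\alpha=\gamma-e$. Take a computable sequence of rational numbers with upper limit $\gamma$, subtract $e$, and truncate the terms to $[0,1]$. We obtain a computable sequence $(q_j)$ in $[0,1]$ with $\limsup_jq_j=\alpha$. Choose computably $a_j,b_j\in\NN$ such that
\[
q_j=\frac{a_j}{a_j+b_j}\qquad\text{and}\qquad a_j+b_j>j.
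\]
Let $\cM$ be the machine that proceeds as follows.
\begin{itemize}
\item[(a)] It runs the counter machine of Lemma \ref{lem-minsky} on the first four registers, and adds $1$ to the fifth register at each step. This phase takes some number $\tau_j\ge1$ of steps and ends with $(a_j,b_j,0,0,\tau_j)$.
\item[(b)] In one step, it replaces $c$ by $(c_1c_5,c_2c_5,0,0,0)$.
\item[(c)] In a single marked state, it decreases the first register by $1$ at each step. When it finds this register equal to zero, it moves on to (d).
\item[(d)] In a single unmarked state, it does the same with the second register, and then halts.
\end{itemize}
No other state is marked. We have
\[
t_j=(a_j+b_j+1)\tau_j+3>j\qquad\text{and}\qquad m_j=a_j\tau_j+1.
\]
All register values are at most $j+t_j\le2t_j$, and $|m_j/t_j-q_j|\le4/(a_j+b_j)\to0$. By Proposition \ref{prop-mach}, Lemma \ref{lem-delta} and \eqref{eq-gk}, there is a Koszul algebra of GK dimension $e+\limsup_jm_j/t_j=e+\alpha=\gamma$.
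\end{proof}

\subsection{Segre products}

We finish by arranging two algebras to reach their maximal growth at widely separated scales. This idea is familiar from the examples for tensor products in \cite{Wa}.

\begin{thm}\label{thm-segre}
There are Koszul algebras $A$ and $B$ of GK dimension $201$ such that $\GKdim A\circ_\psi B=400$ for every twisting map $\psi$, including the flip.
\end{thm}

\begin{proof}
For $s\in\{0,1\}$, let $\cM_s$ be the following machine. On input $j$, it first sets $(c_1,c_2)=(2j+s,2)$. While $c_1\ne0$, it replaces $(c_1,c_2)$ by $(c_1-1,c_2^2)$. It then counts $c_2$ down to zero in a marked state, and halts.

Put $i=2j+s$ and $\lambda_i=2^{2^i}$. Then $t_j=\lambda_i+i+3$ and $m_j=\lambda_i+1$, and the hypotheses of Proposition \ref{prop-mach} hold. Let $A$ and $B$ be the Koszul algebras obtained from $\cM_0$ and $\cM_1$ with $e=200$, and let $S_0$ and $S_1$ be the corresponding functions. By Lemma \ref{lem-delta}, $\delta(S_0)=\delta(S_1)=1$. Hence $A$ and $B$ have GK dimension $201$.

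Write $\nu_i$ for the integer $n_j$ belonging to $\cM_s$, where $i=2j+s$. Thus $\log_2\nu_i=\lambda_i+i+O(1)$. Given a large $n$, let $i$ be the largest index with $\nu_i\le n$. One of the sums $S_0(n)$ and $S_1(n)$ involves only indices at most $i$, and the other only indices at most $i-1$. Since $\lambda_{i-1}=\sqrt{\lambda_i}$, we get
\[
S_0(n)S_1(n)=O\bigl(2^{\lambda_i+\sqrt{\lambda_i}}\bigr)\le n^{1+o(1)}.
\]
On the other hand $S_0S_1\ge S_0$ eventually, so $\delta(S_0S_1)=1$.

The algebra $A\circ_\psi B$ is generated in degree one, and $\dim(A\circ_\psi B)_n=\dim A_n\cdot\dim B_n$. It therefore satisfies \eqref{eq-est} with $e=399$ and $S=S_0S_1$. By \eqref{eq-gk}, its GK dimension is $400$.
\end{proof}

\end{document}
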